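\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{Assumption}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Hydrodynamic limit for condensing zero-range processes.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Summary.} We determine the diffusive limit of the symmetric
nearest-neighbour zero-range process with condensation, in every dimension and
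from arbitrary initial configurations of bounded mean density. It\^o's formula
for an $H^{-1}$ norm replaces the two-blocks estimate. The expected saturated
filtration equation holds as soon as the initial densities converge in
$L^1+H^{-1}$, which is automatic in dimension one. In higher dimensions that
equation can fail, and we identify the system which takes its place.

\medskip
{\bf 2020 AMS-classification}: 60K35; 82C22; 35K65; 35B27.

\section{Introduction}

Let $d\ge1$, $\T=\R^d/\Z^d$, $\T_N=(\Z/N\Z)^d$ with $N\ge3$, and
$\N=\{0,1,\dots\}$. The zero-range process $(\eta_t)$ is the Markov process on
$\N^{\T_N}$ with generator $N^2L$, where
\begin{equation}\label{gen}
LF(\eta)=\sum_x\sum_{y\sim x}g(\eta(x))
\big[F(\eta-\delta_x+\delta_y)-F(\eta)\big].
\end{equation}
Here $y\sim x$ means that $x,y$ are nearest neighbours, and $\delta_x$ is the
indicator function of $x$.

\begin{Assumption}\label{Ag}
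$g(0)=0$, $g(k)>0$ for $k\ge1$, and $g(k)\to\vp_c\in(0,\infty)$ as $k\to\infty$.
\end{Assumption}

Put $w(k)=1/(g(1)\cdots g(k))$, $w(0)=1$, and for $0\le\vp<\vp_c$
$$
Z(\vp)=\sum_kw(k)\vp^k,\qquad \nu_\vp(k)=\frac{w(k)\vp^k}{Z(\vp)},\qquad
R(\vp)=\sum_kk\,\nu_\vp(k).
$$
The product measures with marginal $\nu_\vp$ are reversible. The parameter
$\vp$ is their fugacity and $R(\vp)$ their density. The process is called
condensing under the next condition.

\begin{Assumption}\label{Ac}
$\rho_c:=\lim_{\vp\uparrow\vp_c}R(\vp)<\infty$.
\end{Assumption}

The standard examples, from \cite{Ev}, are $g(k)=1+\beta/k$ with $\beta>2$, and
$g(k)=1+\beta/k^\alpha$ with $\beta>0$, $0<\alpha<1$. We set $\Phi=R^{-1}$ on
$[0,\rho_c)$ and $\Phi=\vp_c$ on $[\rho_c,\infty)$. A function $f$ on $\T_N$ is
identified with the step function $\xi\mapsto f(\lfloor N\xi\rfloor)$ on $\T$.

\begin{Assumption}\label{A0}
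The initial configurations $\eta_0^N$ are deterministic, contain at most $MN^d$
particles, and $\eta^N_0(\xi)\,d\xi$ converges weakly to a measure $\rho_0$
on $\T$.
\end{Assumption}

Two deterministic equations are attached to the process. One lives on the
lattice,
\begin{equation}\label{lat}
\partial_tu=\Delta_N\Phi(u),\qquad u_0=\eta_0,
\end{equation}
with $\Delta_Nf(x)=N^2\sum_{y\sim x}(f(y)-f(x))$. The other is the saturated
filtration equation
\begin{equation}\label{pde}
\partial_t\rho=\Delta\Phi(\rho),\qquad\rho|_{t=0}=\rho_0 .
\end{equation}
For $\rho_0\in L^1$, a solution of \eqref{pde} is a nonnegative
$\rho\in L^\infty(0,\infty;L^1)$ such that
$\rho_t=\rho_0+\Delta\int_0^t\Phi(\rho_s)ds$ as distributions, for a.e.\ $t$.

Without condensation, the derivation of \eqref{pde} by the entropy method of
\cite{GPV} is classical, see Chapter 5 of \cite{KL}. For condensing processes
much is known about the stationary states \cite{JMP,GSS,AL} and, on a fixed
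finite graph, about the formation and motion of the condensate \cite{BJL,BL}.
Their hydrodynamic limit has remained an open problem. The closest results
known to us are the following two. Stamatakis \cite{St} obtained \eqref{pde} by
the relative entropy method, starting from local equilibrium with a regular
profile which is everywhere below $\rho_c$. For general data, Loulakis and
Stamatakis \cite{LS} proved that the limit points solve \eqref{pde} in a
generalized Young measure sense. They obtain a closed equation conditionally on
a two-blocks estimate, of which they prove one side.

We solve the problem for the dynamics \eqref{gen}.
\begin{itemize}
\item From every initial configuration, the process stays close to the solution
of \eqref{lat} and is in local equilibrium (Theorem \ref{T1}).
\item If $\eta_0^N\to\rho_0$ in $L^1+H^{-1}$, the limit is given by
\eqref{pde}, or by its natural extension to measures. This covers uniformly
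integrable data with profiles of any height, and all data when $d=1$. For
integrable profiles of mass less than $\rho_c$, the condition is also necessary
for local equilibrium around the solution of \eqref{pde} (Theorem \ref{T3}).
\item For $d\ge2$ the limit is not determined by $\rho_0$. Every limit point is
the unique solution of a system with memory which, for regular data, reads
\begin{equation}\label{mem}
\partial_t\rho=\Delta\vp,\qquad
\vp=\Phi\big(\rho-r(\xi,v)\rho_0\big),\qquad \partial_tv=\vp_c-\vp .
\end{equation}
The function $r$ is computed from the initial configurations through a static
problem and does not depend on $g$ (Theorem \ref{T2}).
\end{itemize}
We give no rates of convergence. We do not treat asymmetric jumps of mean zero,
which \cite{St} allows for subcritical profiles.

Our starting point is the uniqueness proof of R\"ockner and Russo \cite{RR} for
stochastic Fokker-Planck and porous media equations, whose deterministic
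ancestor is \cite{BC}. They apply It\^o's formula to the squared $H^{-1}$ norm
of the difference of two solutions. The second order term then becomes a term
of order zero with a sign, so that neither regularity nor nondegeneracy is
needed. This suits \eqref{pde}, which degenerates completely above $\rho_c$.
We take as the two solutions the particle system and the solution of
\eqref{lat}.

The $H^{-1}$ norm has been used for other hydrodynamic limits in
\cite{CY,ES,FS,GQ}. Here the sign has to survive the presence of sites with
unboundedly many particles, and the main new ingredient for this is Lemma
\ref{Lemit}. Its proof uses the local entropy argument of Holley and Fritz
\cite{Ho,Fr}. On the analytic side, the variable $v$ is Duvaut's transform
\cite{Du}. The function $r$ is a lattice version of the relaxed obstacles of
\cite{DL} and of the extra term of \cite{CM}. The role of $L^1+H^{-1}$ for
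measures comes from \cite{BGO}. For filtration equations with bounded
nonlinearity, the persistence of mass on sets of zero capacity is known, see
\cite{PST}.

Section \ref{S2} collects notation and standard facts. Section \ref{S3}
compares the process with \eqref{lat}. Section \ref{S4} identifies the limit
for arbitrary data, and Section \ref{S5} decides when it reduces to
\eqref{pde}.

\section{Preliminaries}\label{S2}

Assumptions \ref{Ag} and \ref{Ac} hold throughout. We write
$\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and the norm of
$L^2(\T)$. The discrete gradient $\nabla_N$ consists of the forward differences
multiplied by $N$, so that $\|\nabla_Nf\|^2=-\la f,\Delta_Nf\ra$. For a lattice
function $z$ of mean zero we set
$\|z\|_{-1}^2=\la z,(-\Delta_N)^{-1}z\ra$. In lattice expressions, continuous
functions on $\T$ are evaluated at the points $x/N$.

We write $f^N\rightsquigarrow f$ if $\|f^N\|_\infty+\|\nabla_Nf^N\|$ is bounded
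and $f^N\to f$ in $L^2$. Then $f\in H^1\cap L^\infty$ and
$\nabla_Nf^N\to\nabla f$ weakly in $L^2$. The bound alone implies convergence
in this sense along a subsequence.

The marginal of a measure $\mu$ on the sites of $\Lambda$ is $\mu^\Lambda$, and
$\nu_\vp^\Lambda=\nu_\vp^{\otimes\Lambda}$. Total variation distances are
normalized to be at most $1$.

\begin{rem}\label{Rphi}
Since $\vp(\log Z)'=R\le\rho_c$, we have $Z(\vp_c)<\infty$. Thus
$\vp\mapsto\nu_\vp$ is defined and continuous in total variation on
$[0,\vp_c]$, and $R$ is a homeomorphism from this interval onto $[0,\rho_c]$.
As $\vp R'(\vp)$ is the variance of $\nu_\vp$ and $R'(0)=1/g(1)$, the function
$R'$ is bounded away from zero. Hence $\Phi$ is Lipschitz. Put
$$
b(k,a)=(k-a)\big(g(k)-\Phi(a)\big)-g(k),\qquad k\in\N,\ a\in[0,\rho_c].
$$
Under $\nu_\vp$ the means of $g(k)$ and $kg(k)$ are $\vp$ and $\vp(R(\vp)+1)$.
Therefore
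\begin{equation}\label{sign}
\sum_kb(k,a)\nu_\vp(k)=\big(R(\vp)-a\big)\big(\vp-\Phi(a)\big)\ge0 .
\end{equation}
Moreover $g(k)\to\vp_c\ge\Phi(a)$, so for each $\eps>0$ there is $C_\eps$ with
\begin{equation}\label{lower}
b(k,a)+\eps k\ge-C_\eps\qquad\text{for all }k,a .
\end{equation}
\end{rem}

Equation \eqref{lat} has a unique solution, which is nonnegative and conserves
mass. We split it into a fluid and a condensed part, and we integrate the
fugacity in time:
\begin{equation}\label{acv}
a_t=u_t\wedge\rho_c=R(\Phi(u_t)),\qquad c_t=u_t-a_t,\qquad
v_t=\int_0^t(\vp_c-\Phi(u_s))\,ds .
\end{equation}

\begin{lem}\label{Llat}
Let $\la\eta_0,1\ra\le M$. Then $t\mapsto c_t(x)$ is nonincreasing for each
$x$, and
\begin{gather}
\int_0^\infty\|\nabla_N\Phi(u_t)\|^2dt\le\vp_cM,\label{energy}\\
\eta_0-\Delta_Nv_t=a_t+c_t,\qquad c_tv_t=0 .\label{obst}
\end{gather}
\end{lem}

\begin{proof}
For \eqref{energy}, differentiate $\la\Psi(u_t),1\ra$, where
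$\Psi(u)=\int_0^u\Phi\le\vp_cu$. If $u_t(x)>\rho_c$, then $\Phi(u_t)$ is
maximal at $x$, so $\partial_tu_t(x)\le0$. Hence $c$ is nonincreasing. In
particular $c_t(x)>0$ forces $\Phi(u_s(x))=\vp_c$ for all $s\le t$, that is
$v_t(x)=0$. The first identity in \eqref{obst} is \eqref{lat} integrated in
time.
\end{proof}

Let $\Lambda$ be a finite set of sites and $\mu$ a probability on $\N^\Lambda$.
Put $w(\omega)=\prod_xw(\omega(x))$ and $h=\mu/w$. For a bond
$e=\{x,y\}\subset\Lambda$ define
$$
D_e(\mu)=\sum_{\omega\in\N^\Lambda}w(\omega)
\Big(\sqrt{h(\omega+\delta_x)}-\sqrt{h(\omega+\delta_y)}\Big)^2 .
$$
Since $w(\omega)h(\omega+\delta_x)=g(\omega(x)+1)\mu(\omega+\delta_x)$, this is
a squared Hellinger distance. It is lower semicontinuous, and it does not
increase when $\mu$ is replaced by its marginal on a subset containing $e$.
If $L_e$ is the part of $L$ due to jumps along $e$ and $F$ is bounded, then
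\begin{equation}\label{ibp}
\int L_eF\,d\mu=-\sum_\omega w(\omega)
\big[h(\omega+\delta_x)-h(\omega+\delta_y)\big]
\big[F(\omega+\delta_x)-F(\omega+\delta_y)\big].
\end{equation}
We will use this together with $(p-q)\log(p/q)\ge4(\sqrt p-\sqrt q)^2$.

\begin{lem}\label{Lent}
\begin{enumerate}
\item[i)] If $\la\eta_0,1\ra\le M$, the law $\mu_t$ of $\eta_t$ satisfies
$$\int_0^\infty\sum_eD_e(\mu_t)\,dt\le C(g,M)N^{d-2}.$$
\item[ii)] Let $\mu$ be a probability on $\N^{\Z^d}$ with $D_e(\mu^\Lambda)=0$
for all cubes $\Lambda$ and all bonds $e\subset\Lambda$. Then
$\mu=\int\nu_\vp^{\Z^d}\,\Gamma(d\vp)$ for a probability $\Gamma$ on
$[0,\vp_c]$.
\end{enumerate}
\end{lem}

\begin{proof}
i) There are at most $2^{(M+1)N^d}$ configurations with the same number of
particles as $\eta_0$, and on them $|\log w|\le CMN^d$. So
$H_t=\sum\mu_t\log(\mu_t/w)$ satisfies $|H_t|\le CN^d$. By \eqref{ibp},
$H_t'\le-4N^2\sum_eD_e(\mu_t)$ for $t>0$.

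ii) For a cube $\Lambda$, the ratio $\mu^\Lambda/w$ depends only on the number
of particles. By summation the same holds for every finite $\Lambda$. Thus
$\mu$ is exchangeable, and by de Finetti's theorem it is the mean of
$q^{\otimes\Z^d}$ for a random probability $q$ on $\N$. With $p=q/w$, the mean
of $p(k_1)p(k_2)p(k_3)p(k_4)$ depends only on $k_1+\dots+k_4$. Expanding the
square, we find that $[p(k+1)p(j)-p(k)p(j+1)]^2$ has mean zero for all $j,k$.
So $p$ is a.s.\ a geometric sequence. This means that $q=\nu_\vp$ with
$Z(\vp)<\infty$, hence $\vp\le\vp_c$.
\end{proof}

Let $\cB=L^1(\T)+H^{-1}(\T)$, a Banach space for the norm
$$\|z\|_\cB=\inf\{\|z_1\|_{L^1}+\|z_2\|_{H^{-1}}:z=z_1+z_2\}.$$
Its pairing with $H^1\cap L^\infty$ is also denoted by $\la\cdot,\cdot\ra$.
Let $\cV$ be the set of bounded $v\ge0$ on $\T$ such that $\Delta v\ge-C$ for
some constant $C$.

\begin{rem}\label{RB}
\begin{enumerate}
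\item[a)] For a lattice function $f$ we have
$\|\Delta_Nf\|_{H^{-1}}\le\|\nabla_Nf\|$. Indeed, the cell averages of
$F\in H^1$ have a discrete gradient of norm at most $\|\nabla F\|$.
\item[b)] If lattice functions $\zeta^N$ converge to $\zeta$ in $\cB$ and
$f^N\rightsquigarrow f$, then $\la\zeta^N,f^N\ra\to\la\zeta,f\ra$.

To see this, add to the multilinear interpolant of $f^N$ a multiple of a fixed
rescaled bump in each cell, so that the result $F^N$ has cell averages $f^N$.
Then $F^N$ is bounded in $H^1\cap L^\infty$, tends to $f$ in $L^2$, and
$\la\zeta^N,f^N\ra=\la\zeta^N,F^N\ra$.
\item[c)] Let $v\in\cV$ and let $v^\eps$ be its convolution with a radial
mollifier. Since $\|\nabla v^\eps\|^2=-\la v^\eps,\Delta v^\eps\ra\le
C\|v\|_\infty$, we have $v\in H^1$. Locally $v$ is a subharmonic function plus
a smooth one, so $v^\eps$ converges at every point. We always use this
pointwise limit as the representative of $v$.

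Let $\mu\in\cB$ be a nonnegative measure, let $v_1,\dots,v_k\in\cV$, and let
$f=F(\cdot,v_1,\dots,v_k)$ with $F$ locally Lipschitz. Then
\begin{equation}\label{pair}
\int f\,d\mu=\la\mu,f\ra .
\end{equation}
Indeed, this holds for $F(\cdot,v_1^\eps,\dots,v_k^\eps)$, which converges to
$f$ boundedly at every point and weakly in $H^1$.
\end{enumerate}
\end{rem}

\section{On the distance between the process and the lattice equation}
\label{S3}

Let $\mu_{t,x}$ be the law of $(\eta_t(x+y))_{y\in\Z^d}$.

\begin{theo}\label{T1}
Fix $M,T>0$ and a finite set $\Lambda\subset\Z^d$. Let $u$ solve \eqref{lat}.
As $N\to\infty$,
\begin{equation}\label{main}
\sup_{t\le T}\E\|\eta_t-u_t\|_{-1}^2+
\int_0^TN^{-d}\sum_x
\big\|\mu_{t,x}^\Lambda-\nu^\Lambda_{\Phi(u_t(x))}\big\|_\tv\,dt
\longrightarrow0,
\end{equation}
uniformly over all initial configurations with at most $MN^d$ particles.
\end{theo}

\begin{rem}\label{R1}
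\begin{enumerate}
\item[a)] For smooth $f$, the process $\la\eta_t-u_t,f\ra$ is the sum of a
uniformly Lipschitz function of $t$ and of a martingale of variance
$O(N^{-d})$. So \eqref{main} and Doob's inequality give
$\E\sup_{t\le T}|\la\eta_t-u_t,f\ra|\to0$. By the mass bound this extends to
continuous $f$.
\item[b)] In \cite{RR} the main term has a pointwise sign. Here Assumption
\ref{Ac} forces $g$ to exceed its limit $\vp_c$ somewhere, so $g$ is not
monotone. The It\^o correction is also of order one. Both effects are contained
in $b$, which has a sign only on average, see \eqref{sign}.
\end{enumerate}
\end{rem}

The condensed part $c_t$ may sit on a vanishing fraction of the sites, about
which Lemma \ref{Lent} i) says nothing. We therefore need a bound which is
valid at every site.

\begin{lem}\label{Lemit}
For each $\eps>0$ there are $\Theta,N_0$ such that, with $\tau=\Theta N^{-2}$,
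$$
\frac1\tau\,\E\int_0^\tau g(\eta_t(x))\,dt\le\vp_c+\eps
$$
for all $N\ge N_0$, all $x\in\T_N$ and all initial configurations.
\end{lem}

\begin{proof}
We work on the compact space $(\N\cup\{\infty\})^{\Z^d}$, with
$g(\infty)=\vp_c$ and $\infty\pm1=\infty$. By Assumption \ref{Ag}, $LF$ is
continuous whenever $F$ is continuous and depends on finitely many sites. Let
$\cI$ be the set of probabilities $\mu$ with $\int LF\,d\mu=0$ for all such
$F$. It is compact, convex and stable under translations.

Let $N_j,\Theta_j\to\infty$, and choose any sites and any initial
configurations. By Dynkin's formula, every limit point of the averages of
$\mu_{t,x}$ over $t\in[0,\Theta_jN_j^{-2}]$ belongs to $\cI$. It is therefore
enough to prove that
$$\vp^*:=\max_{\mu\in\cI}\int g(\eta(0))\,d\mu\le\vp_c .$$
Suppose that $\vp^*>\vp_c$, and let $\cI^*$ be the compact convex set of
maximizers.

\smallskip
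{\it Step 1: a maximum principle.} Let $\mu\in\cI^*$. For $F$ as above,
$$
\big|L(F1_{\{\eta(0)\le k\}})-1_{\{\eta(0)\le k\}}LF\big|
\le C1_{\{\eta(0)\in\{k,k+1\}\}} .
$$
Letting $k\to\infty$, we see that $\mu$ conditioned on $\{\eta(0)<\infty\}$
belongs to $\cI$. This event has positive probability, because
$g(\infty)<\vp^*$. If its probability were less than one, conditioning would
raise the mean of $g(\eta(0))$ above $\vp^*$. So $\eta(0)<\infty$ a.s.

Summing the identities $\int L1_{\{\eta(0)\le k\}}\,d\mu=0$ over $k\in\N$ now
gives
$$2d\int g(\eta(0))\,d\mu=\sum_{y\sim0}\int g(\eta(y))\,d\mu .$$
Each term on the right is at most $\vp^*$, so each one equals $\vp^*$. Hence
$\cI^*$ is stable under translations, and all its elements are carried by
$\N^{\Z^d}$. Averaging over large cubes and passing to the limit, we obtain a
translation invariant $\mu\in\cI^*$.

\smallskip
{\it Step 2: local entropy production.} The measure $\mu$ need not have a
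finite density, so we use only bounded test functions. Since $\mu$ is carried
by $\N^{\Z^d}$, bounded convergence gives $\int LF\,d\mu=0$ for every bounded
$F$ depending on finitely many sites. Let $Q$ be a cube of side $\ell$, let
$h=\mu^Q/w$, and take $F=\log((h\vee n^{-1})\wedge n)$.

A jump across the boundary of $Q$ changes $\omega\in\N^Q$ into
$\omega'=\omega\pm\delta_x$, at a bounded rate. We have
$h(\omega)(F(\omega')-F(\omega))_+\le h(\omega')$ and
$w(\omega)\le Cw(\omega')$. So each such jump contributes at most
$C\sum_{\omega'}w(\omega')h(\omega')=C$ to $\int LF\,d\mu$. For the bonds inside
$Q$ we use \eqref{ibp} and let $n\to\infty$. Fatou's lemma yields
$$\sum_{e\subset Q}D_e(\mu^Q)\le C\ell^{d-1}.$$

Fix a cube $Q'$ and a bond $e\subset Q'$. The cube $Q$ contains
$\ell^d(1-o(1))$ translates of $Q'$. By translation invariance and the
monotonicity of $D_e$ under marginals, letting $\ell\to\infty$ gives
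$D_e(\mu^{Q'})=0$. Lemma \ref{Lent} ii) then shows that
$\vp^*=\int\vp\,\Gamma(d\vp)\le\vp_c$, a contradiction.
\end{proof}

The next lemma transfers \eqref{sign} to measures with small entropy
production. Write $Q_\ell=\{-\ell,\dots,\ell\}^d$.

\begin{lem}\label{Lloc}
Given $\Lambda$ and $\kappa>0$, there is $\gamma\in(0,1]$ with the following
property. For all $\eps,A>0$ there is $\ell$, with $\Lambda\subset Q_\ell$,
such that every probability $\mu$ on $\N^{\Z^d}$ satisfying
\begin{equation}\label{good}
\sum_{e\subset Q_\ell}D_e(\mu^{Q_\ell})\le\frac1\ell,\qquad
\sum_{y\in\Z^d}2^{-|y|}\int\eta(y)\,d\mu\le A
\end{equation}
also satisfies, for all $a\in[0,\rho_c]$,
\begin{equation}\label{loc}
\int\big[b(\eta(0),a)+\eps\eta(0)\big]d\mu\ge
\gamma\big(\|\mu^\Lambda-\nu^\Lambda_{\Phi(a)}\|_\tv-\kappa\big)-\eps .
\end{equation}
\end{lem}

\begin{proof}
The right-hand side of \eqref{sign} is continuous on
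$[0,\vp_c]\times[0,\rho_c]$ and vanishes only when $\vp=\Phi(a)$. So we can
choose $\gamma\in(0,1]$ with
\begin{equation}\label{gam}
(R(\vp)-a)(\vp-\Phi(a))\ge
\gamma\big(\|\nu_\vp^\Lambda-\nu^\Lambda_{\Phi(a)}\|_\tv-\kappa\big).
\end{equation}
Suppose that for every large $\ell$ some pair $(\mu_\ell,a_\ell)$ satisfies
\eqref{good} and violates \eqref{loc}. By the moment bound, along a subsequence
$a_\ell\to a$ and all finite marginals of $\mu_\ell$ converge in total
variation to those of a probability $\mu$ on $\N^{\Z^d}$. By lower
semicontinuity, Lemma \ref{Lent} ii) applies to $\mu$.

By \eqref{lower}, Fatou's lemma and \eqref{sign}, the lower limit of the
left-hand side of \eqref{loc} is at least
$\int(R(\vp)-a)(\vp-\Phi(a))\Gamma(d\vp)$. By \eqref{gam} and convexity, this
is at least $\gamma(\|\mu^\Lambda-\nu^\Lambda_{\Phi(a)}\|_\tv-\kappa)$. The
right-hand side of \eqref{loc} converges to the same number minus $\eps$, a
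contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The difference $z_t=\eta_t-u_t$ has mean zero and $z_0=0$. Let $G$ solve
$-\Delta_NG=\delta_0-N^{-d}$. For $y\sim x$, the symmetries of the lattice give
$$
\|\delta_y-\delta_x\|^2_{-1}=2N^{-d}\big(G(0)-G(y-x)\big)
=\frac{1-N^{-d}}{d\,N^{d+2}} .
$$
The drift of $z_t$ is $\Delta_N(g(\eta_t)-\Phi(u_t))$. It\^o's formula for the
jump process $\|z_t\|_{-1}^2$ therefore yields
$$
\frac12\frac{d}{dt}\E\|z_t\|^2_{-1}
=-\E\la z_t,g(\eta_t)-\Phi(u_t)\ra+(1-N^{-d})\,\E\la g(\eta_t),1\ra .
$$
We insert $u=a+c$. We have $\Phi(u)=\Phi(a)$, and this equals $\vp_c$ wherever
$c>0$. Hence
\begin{equation}\label{ito}
\frac12\E\|z_t\|^2_{-1}+\int_0^t\E\la b(\eta_s,a_s),1\ra\,ds
\le\int_0^t\la c_s,\E g(\eta_s)-\vp_c\ra\,ds .
\end{equation}
Note that $a$ and $c$ are deterministic. Fix $\kappa,\eps,A>0$, and take
$\gamma,\ell$ from Lemma \ref{Lloc} and $\tau=\Theta N^{-2}$ from Lemma
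\ref{Lemit}. Below, $t\le T$ and $C$ depends only on $d,g,M,T$.

\smallskip
{\it The right-hand side of \eqref{ito}.} Replace $c_s$ by $c_{j\tau}$ on each
interval $[j\tau,(j+1)\tau)$. By \eqref{energy}, the error is at most
$$
C\tau\int_0^T\|\partial_su_s\|\,ds\le
C\tau N\int_0^T\|\nabla_N\Phi(u_s)\|\,ds\le\frac{C\Theta}N .
$$
By the Markov property and Lemma \ref{Lemit}, each complete interval then
contributes at most $\eps\tau M$. The last, incomplete one contributes at most
$C\tau$. So for $N\ge N_0$ the right-hand side is at most $C\eps+C\Theta/N$.

\smallskip
{\it The integral on the left.} Equip $[0,T]\times\T_N$ with the measure
$ds\otimes N^{-d}\sum_x$. By Markov's inequality, mass conservation and Lemma
\ref{Lent} i), the set of $(s,x)$ for which $\mu_{s,x}$ violates \eqref{good}
has measure at most $C/A+C_\ell N^{-2}$. On that set we use \eqref{lower}.
Elsewhere we use \eqref{loc} with $a=a_s(x)$.

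\smallskip
Altogether,
\begin{multline*}
\frac12\E\|z_t\|_{-1}^2+\gamma\int_0^tN^{-d}\sum_x
\|\mu_{s,x}^\Lambda-\nu^\Lambda_{\Phi(u_s(x))}\|_\tv\,ds\\
\le\gamma\kappa T+C\eps+(C_\eps+1)\Big(\frac CA+\frac{C_\ell}{N^2}\Big)
+\frac{C\Theta}N .
\end{multline*}
No constant depends on $\eta_0$, and $\gamma\le1$ does not depend on $\eps$ or
$A$. We let $N\to\infty$, then $A\to\infty$, then $\eps\to0$. This shows that
the upper limit of the supremum over $\eta_0$ of the expression in \eqref{main}
is at most $3\kappa T$. Since $\kappa$ is arbitrary, the theorem follows.
\end{proof}

\section{The hydrodynamic limit for arbitrary initial data}\label{S4}

From now on Assumption \ref{A0} also holds. Before giving a meaning to
\eqref{mem}, we have to construct $r$.

Guided by \eqref{obst}, we call {\it obstacle sequence} a sequence of triples
$(v^N,a^N,c^N)$ of nonnegative lattice functions, with $v^N$ and $a^N$
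uniformly bounded, such that
\begin{equation}\label{os}
\eta_0^N-\Delta_Nv^N=a^N+c^N,\qquad c^Nv^N=0 .
\end{equation}
Where $c^N>0$, the function $v^N$ is minimal, so $\Delta_Nv^N\ge0$. Hence
$c^N\le\eta_0^N$. Multiplying \eqref{os} by $v^N$ gives
\begin{equation}\label{osen}
\la\eta_0^N,v^N\ra+\|\nabla_Nv^N\|^2=\la a^N,v^N\ra .
\end{equation}
So along a subsequence $v^N\rightsquigarrow v$, $a^N\to a$ weakly-$*$ in
$L^\infty$, and $c^N\to\theta\rho_0$ weakly as measures, with $0\le\theta\le1$.
Such a limit $(v,a,\theta)$ satisfies
\begin{equation}\label{oslim}
(1-\theta)\rho_0=a+\Delta v .
\end{equation}
In particular $v\in\cV$ and $(1-\theta)\rho_0\in H^{-1}$.

For rational $s>0$ and integer $K\ge1$, let $\psi=\psi^N_{s,K}$ be the
minimizer of
$$
\tfrac12\|\nabla_N\psi\|^2+\tfrac K2\|\psi-s\|^2+\la\eta_0^N,\psi\ra
$$
among nonnegative lattice functions. Put
$c^N_{s,K}=\eta_0^N-\Delta_N\psi-K(s-\psi)$.

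\begin{rem}\label{Rcor}
\begin{enumerate}
\item[a)] Truncation shows that $\psi\le s$. The optimality conditions then say
that $(\psi,K(s-\psi),c^N_{s,K})$ is an obstacle sequence. Comparison with the
constant $s$ gives
\begin{equation}\label{cor}
\|\nabla_N\psi\|^2+K\|\psi-s\|^2\le2sM .
\end{equation}
\item[b)] Let $s\le s'$ and $K\le K'$, with corresponding $(\psi,c)$ and
$(\psi',c')$. Then $\psi\le\psi'$ and $c\ge c'$. Indeed, at a positive maximum
of $\psi-\psi'$ we would have $c=0$ and
$$0\le-\Delta_N(\psi-\psi')=K(s-\psi)-K'(s'-\psi')-c'<0.$$
Where $c'>0$, it follows that $\psi=\psi'=0$, and so
$c-c'=\Delta_N(\psi'-\psi)+K's'-Ks\ge0$.
\end{enumerate}
\end{rem}

\begin{defi}\label{Dr}
The initial configurations have {\bf retention function} $r=(r_s)$ if, for all
$s$ and $K$, the measures $c^N_{s,K}\,d\xi$ converge weakly to a limit
$r_{s,K}\,\rho_0$, and $r_s=\lim_{K\to\infty}r_{s,K}$ holds $\rho_0$-a.e.

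For Borel functions $v\ge0$ and $0\le\theta\le1$ we write
$\theta\in r(\cdot,v)$ if, for every rational $s>0$ and $\rho_0$-a.e.,
\begin{equation}\label{graph}
\theta\ge r_s\ \text{ on }\{v<s\},\qquad\theta\le r_s\ \text{ on }\{v>s\}.
\end{equation}
\end{defi}

By Remark \ref{Rcor} b) and a diagonal argument, every subsequence of
$(\eta_0^N)$ has a further subsequence with a retention function, and $r_s$ is
nonincreasing in $s$. One may read $r_s(\xi)$ as the fraction of the initial
mass at $\xi$ which is still trapped when the accumulated fugacity deficit $v$
has reached $s$.

\begin{defi}\label{Dsol}
Let $\vp:(0,\infty)\times\T\to[0,\vp_c]$ be measurable, and put
$$v_t=\int_0^t(\vp_c-\vp_{t'})\,dt',\qquad\rho_t=\rho_0-\Delta v_t .$$
We call $(\rho,\vp)$ a {\bf solution of \eqref{mem}} with data $(\rho_0,r)$ if
for a.e.\ $t$ there is a Borel function $0\le\theta_t\le1$ such that
\begin{equation}\label{sol}
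\rho_t=R(\vp_t)\,d\xi+\theta_t\rho_0,\qquad\theta_t\in r(\cdot,v_t).
\end{equation}
\end{defi}

The first relation in \eqref{sol} gives $\Delta v_t\ge-\rho_c$. So $v_t\in\cV$,
and the second relation makes sense by Remark \ref{RB} c).

\begin{theo}\label{T2}
Suppose that the initial configurations have retention function $r$. Then
\eqref{mem} has exactly one solution $(\rho,\vp)$ with data $(\rho_0,r)$, and
$\nabla\vp\in L^2((0,\infty)\times\T)$. For all $T>0$, $f\in C(\T)$ and finite
$\Lambda\subset\Z^d$,
\begin{gather}
\E\sup_{t\le T}\Big|\la\eta_t,f\ra-\int f\,d\rho_t\Big|\longrightarrow0,
\label{H1}\\
\int_0^T\!\!\int_\T\big\|\mu^\Lambda_{t,\lfloor N\xi\rfloor}
-\nu^\Lambda_{\vp_t(\xi)}\big\|_\tv\,d\xi\,dt\longrightarrow0 .\label{H2}
\end{gather}
\end{theo}

The constitutive relation comes from the following static statement.

\begin{lem}\label{Lstat}
Under the hypothesis of Theorem \ref{T2}, every subsequential limit
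$(v,a,\theta)$ of an obstacle sequence satisfies $\theta\in r(\cdot,v)$.
\end{lem}

\begin{proof}
Consider a second obstacle sequence which converges to $(v',a',\theta')$ along
the same subsequence. Put $y^N=v^N-v'^N$ and $y=v-v'$. By \eqref{os} we have
$(c^N-c'^N)y^N\le0$. So for smooth $f\ge0$,
$$\la\nabla_Ny^N,\nabla_N(fy^N)\ra\le\la a^N-a'^N,fy^N\ra .$$
Expand the left-hand side by the discrete product rule. The term
$\la f,|\nabla_Ny^N|^2\ra$ is weakly lower semicontinuous, and all the other
terms converge. Thus $\la-\Delta y-a+a',fy\ra\le0$. By \eqref{oslim} and
\eqref{pair} this reads $\int fy(\theta-\theta')\,d\rho_0\le0$. Since $f$ is
arbitrary,
\begin{equation}\label{mono}
(\theta-\theta')(v-v')\le0\qquad\rho_0\text{-a.e.}
\end{equation}

Any limit point $\psi_{s,K}$ of $\psi^N_{s,K}$ solves
$(K-\Delta)(s-\psi_{s,K})=(1-r_{s,K})\rho_0$. So the whole sequence converges,
and \eqref{mono} applies with $(v',\theta')=(\psi_{s,K},r_{s,K})$. Since
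$\psi_{s,K}\le s$, we get $\theta\le r_s$ on $\{v>s\}$.

Let $\psi_s=\sup_K\psi_{s,K}$. On $\{v<s=\psi_s\}$, \eqref{mono} gives
$\theta\ge r_s$. By \eqref{cor}, $\psi_{s,K}\to s$ weakly in $H^1$ as
$K\to\infty$. Hence, by \eqref{pair},
$$\int(s-\psi_{s,K})(1-\theta)\,d\rho_0\longrightarrow0 .$$
So on $\{\psi_s<s\}$ we have $\theta=1\ge r_s$, $\rho_0$-a.e. This proves
\eqref{graph}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
{\it Uniqueness.} Given two solutions, put $y=v^1-v^2$ and
$h=R(\vp^2)-R(\vp^1)$. Since $\partial_ty=\vp^2-\vp^1$, we have $h>0$ wherever
$\partial_ty>0$. By \eqref{sol} and \eqref{graph}, for a.e.\ $t$,
\begin{equation}\label{diff}
h_t-\Delta y_t=(\theta^1_t-\theta^2_t)\rho_0,\qquad
\theta_t^1\le\theta_t^2\quad\rho_0\text{-a.e. on }\{y_t>0\}.
\end{equation}
We test this with the increments of the running maximum
$Y_t=\max_{t'\le t}y_{t'}$.

Fix $T$. Let $t_0=0$ and $t_k=(k-1+\alpha_n)/n$ for $k\ge1$. By averaging over
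the shift, we can choose $\alpha_n\in(0,1)$ so that \eqref{diff} holds at every
$t_k$, $k\ge1$, and so that $\sum_kh_{t_k}1_{(t_{k-1},t_k]}\to h$ in
$L^1((0,T)\times\T)$ as $n\to\infty$. Put
$$Y^{(k)}=\max(0,y_{t_1},\dots,y_{t_k}),\qquad J_k=Y^{(k)}-Y^{(k-1)}\ge0 .$$
On $\{J_k>0\}$ we have $y_{t_k}=Y^{(k)}>0$. So \eqref{diff} and \eqref{pair}
give
$$
\la h_{t_k},J_k\ra\le-\la\nabla y_{t_k},\nabla J_k\ra
=-\la\nabla Y^{(k)},\nabla J_k\ra
\le\tfrac12\|\nabla Y^{(k-1)}\|^2-\tfrac12\|\nabla Y^{(k)}\|^2 .
$$
Hence $\sum_{t_k\le T}\la h_{t_k},J_k\ra\le0$.

The piecewise linear interpolants of $(Y^{(k)})$ are $\vp_c$-Lipschitz in time
and converge uniformly to $Y$. Their time derivatives therefore converge
weakly-$*$ to $\partial_tY$, and we obtain
$\int_0^T\la h,\partial_tY\ra\,dt\le0$. Now $\partial_tY\ge0$. Moreover, a.e.\
on $\{\partial_tY>0\}$ we have $Y=y$ and $\partial_ty=\partial_tY$, hence
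$h>0$. It follows that $Y=0$, that is $v^1\le v^2$. By symmetry $v^1=v^2$.

\smallskip
{\it Existence and convergence.} Let $u^N$ solve \eqref{lat}, let
$\vp^N=\Phi(u^N)$, and define $a^N,c^N,v^N$ by \eqref{acv}. For smooth $f$, the
functions $t\mapsto\la u^N_t,f\ra$ are uniformly Lipschitz. By Lemma
\ref{Llat}, the total variation of $t\mapsto\la c_t^N,f\ra$ is at most
$M\|f\|_\infty$. By Helly's theorem, every subsequence has a further one along
which $a_t^N\to a_t$ weakly-$*$ for every $t$. The spatial mollifications of
$a^N$ then converge in $L^2((0,T)\times\T)$.

By \eqref{energy}, a spatial translation by $\xi$ changes $\vp^N$ by at most
$C(|\xi|+1/N)$ in $L^2((0,T)\times\T)$. Since $a^N=R(\vp^N)$ and $R$ is
uniformly continuous, the mollification error for $a^N$ is small in $L^2$,
uniformly for large $N$. Thus $a^N\to a$ and $\vp^N\to\vp:=\Phi(a)$ strongly in
$L^2((0,T)\times\T)$, for every $T$. In particular $a=R(\vp)$, and
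$\nabla\vp\in L^2$ by \eqref{energy}.

With $v$ and $\rho$ as in Definition \ref{Dsol}, we deduce that $v_t^N\to v_t$
in $L^2$ and that $u^N_t=\eta_0^N-\Delta_Nv^N_t\to\rho_t$ weakly, uniformly on
$[0,T]$. For each $t$, \eqref{obst} says that $(v_t^N,a_t^N,c_t^N)$ is an
obstacle sequence. Lemma \ref{Lstat} yields \eqref{sol}, so $(\rho,\vp)$ is a
solution. By uniqueness, the whole sequence $(u^N,\vp^N)$ converges. Finally
\eqref{H1} and \eqref{H2} follow from Theorem \ref{T1}, Remark \ref{R1} a) and
the continuity of $\vp\mapsto\nu_\vp$.
\end{proof}

\section{Validity of the saturated filtration equation}\label{S5}

We say that sets $S_N\subset\T_N$ have {\it vanishing capacity} if there are
functions $\chi_N:\T_N\to[0,1]$, equal to $1$ on $S_N$, with
$\|\chi_N\|+\|\nabla_N\chi_N\|\to0$.

\begin{theo}\label{T3}
\begin{enumerate}
\item[i)] Let $\eta_0^N=\zeta^N+\sigma^N$ with nonnegative lattice functions
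$\zeta^N,\sigma^N$. Suppose that $\zeta^N\to\zeta$ in $L^1+H^{-1}$, that
$\sigma^N\to\sigma$ weakly as measures, and that the supports of $\sigma^N$
have vanishing capacity. Then \eqref{H1} and \eqref{H2} hold along the whole
sequence, where $(\rho,\vp)$ is the solution of \eqref{mem} with
$r_s=d\sigma/d\rho_0$ for all $s$. For a.e.\ $t$,
\begin{equation}\label{dec}
\rho_t=\sigma+R(\vp_t)\,d\xi+\lambda_t,\qquad0\le\lambda_t\le\zeta,\qquad
\lambda_t(\{v_t>0\})=0 .
\end{equation}
If $\zeta\in L^1$, then $\rho-\sigma$ is the unique solution of \eqref{pde}
starting from $\zeta$, and $\vp=\Phi(\rho-\sigma)$.
\item[ii)] Let $\rho_0\in L^1$ with $\int\rho_0<\rho_c$, and let $\rho$ solve
\eqref{pde}. Then \eqref{H1} and \eqref{H2} hold with $\vp=\Phi(\rho)$ for all
$T,f,\Lambda$ if and only if $\eta_0^N\to\rho_0$ in $L^1+H^{-1}$.
\end{enumerate}
\end{theo}

\begin{rem}
\begin{enumerate}
\item[a)] Bounded subsets of $L^\infty$ are relatively compact in $H^{-1}$. So
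if $(\eta_0^N)$ is uniformly integrable, part i) applies with $\sigma^N=0$, and
\eqref{pde} holds however far $\rho_0$ exceeds $\rho_c$.

By conditioning on $\eta_0^N$, the case $\sigma^N=0$ extends to random data
which converge to $\rho_0$ in $\cB$ in probability, with convergence in
probability in \eqref{H1}. An example is given by independent occupation
numbers with bounded variances and means $\rho_0(x/N)$, $\rho_0$ continuous.

\item[b)] If $d=1$, bounded sets of measures are relatively compact in
$H^{-1}$. So part i) applies with $\sigma^N=0$ under Assumption \ref{A0} alone.
Here $\vp_t$ is continuous for a.e.\ $t$. By \eqref{dec}, a macroscopic
condensate stays in place and holds the fugacity at $\vp_c$ there for as long
as it survives.

\item[c)] For a single site one can achieve
$\|\chi\|^2+\|\nabla_N\chi\|^2\le CN^{2-d}$ if $d\ge3$, using $\chi=\delta_x$.
If $d=2$ one can achieve $C/\log N$, using a logarithmic cut-off. Taking
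maxima, we see that sets of $o(N^{d-2})$, respectively $o(\log N)$, sites have
vanishing capacity. So for $d\ge2$ finitely many macroscopic condensates are
frozen and do not affect the fluid.

If the number of such sites tends to infinity slowly, any measure $\sigma$ can
be obtained with $\zeta=0$. Thus a smooth nonconstant profile $\rho_0<\rho_c$
may remain at rest, in violation of \eqref{pde}. These data have relative
entropy $O(N^d)$ with respect to $\nu_\vp^{\T_N}$, $0<\vp<\vp_c$. The usual
hypotheses of the entropy method therefore do not imply \eqref{pde}.

\item[d)] The memory in \eqref{mem} does occur. Let $d\ge3$, $N=k^d$ and
$\ell=k^2$, so that $\ell^d=N^2$. Put $\lfloor mN^2\rfloor$ particles on each
site of $\ell\Z^d$ and none elsewhere. Then $\rho_0\equiv m$.

The function $\psi=\psi^N_{s,K}$ is $\ell$-periodic. Write
$\eta_0^N-c^N_{s,K}=qN^2$ on the occupied sites. Then $s-\psi(0)=qG_N$, where,
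with $\omega(p)=2\sum_i(1-\cos2\pi p_i)$,
$$
G_N=\ell^{-d}\sum_{p\in(\ell^{-1}\Z/\Z)^d}\frac1{KN^{-2}+\omega(p)}
\longrightarrow\frac1K+G_*,\qquad G_*=\int_\T\frac{dp}{\omega(p)} .
$$
The relation $c^N_{s,K}\psi=0$ gives
$q=\min(N^{-2}\lfloor mN^2\rfloor,s/G_N)$. Hence $r_s=(1-s/(mG_*))_+$. The
fluid density $a=R(\vp)$ thus starts from $0$ and follows
$G_*a'=\vp_c-\Phi(a)$ as long as $a<m$.
\end{enumerate}
\end{rem}

\begin{proof}[Proof of Theorem \ref{T3}]
i) Take any subsequence with a retention function $r$. By Theorem \ref{T2}, the
convergence statements follow once we show that $r_s\rho_0=\sigma$.

Fix $s,K$. Write $(\psi^N,a^N,c^N)$ for the obstacle sequence of Remark
\ref{Rcor} a), and $(\psi,a,r_{s,K})$ for its limit. By \eqref{oslim},
$$\lambda:=r_{s,K}\rho_0-\sigma=\zeta-\Delta\psi-a\in\cB .$$
Let $f\ge0$ be smooth. Since $\sigma^N(1-\chi_N)=0$, Remark \ref{RB} b) gives
$$
\la c^N,f(1-\chi_N)\ra=\la\zeta^N-\Delta_N\psi^N-a^N,f(1-\chi_N)\ra
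\longrightarrow\la\lambda,f\ra .
$$
As $c^N\le\eta^N_0$, the left-hand side lies between $0$ and
$\la\zeta^N,f\ra$. So $0\le\lambda\le\zeta$.

By \eqref{osen},
$\la\zeta^N,\psi^N\ra+\|\nabla_N\psi^N\|^2\le\la a^N,\psi^N\ra$. Passing to the
limit and using \eqref{pair}, we get $\int\psi\,d\lambda\le0$. Therefore
$$s\,\lambda(\T)\le\int(s-\psi)\,d\lambda\le\la\zeta,s-\psi_{s,K}\ra .$$
By \eqref{cor}, $s-\psi_{s,K}$ tends to $0$ in $L^2$ as $K\to\infty$ and stays
bounded in $H^1\cap L^\infty$. So the right-hand side tends to $0$, which
proves $r_s\rho_0=\sigma$.

With this $r$, \eqref{graph} says that $\theta_t\rho_0\ge\sigma$, with equality
on $\{v_t>0\}$. This is \eqref{dec}. If $\zeta\in L^1$, then
$\lambda_t\in L^1$. Since $\vp=\vp_c$ a.e.\ on $\{v=0\}$, we obtain
$\vp=\Phi(\rho-\sigma)$. So $\rho-\sigma$ solves \eqref{pde}.

Uniqueness for \eqref{pde} is the argument of \cite{BC,RR}. For two solutions
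put $y_t=\int_0^t(\Phi(\rho^1)-\Phi(\rho^2))$, so that
$\Delta y=\rho^1-\rho^2$. Mollify in space. Since $\Phi$ is bounded and
nondecreasing,
$$
\tfrac12\|\nabla y_t^\eps\|^2
=-\int_0^t\la(\rho^1-\rho^2)^\eps,\partial_ty^\eps\ra
\ \xrightarrow[\eps\to0]{}\
-\int_0^t\la\rho^1-\rho^2,\Phi(\rho^1)-\Phi(\rho^2)\ra\le0 .
$$
Hence $\nabla y=0$ and $\rho^1=\rho^2$.

\smallskip
ii) Sufficiency is contained in i). For necessity, take any subsequence with a
retention function $r$. Comparing the two limits in \eqref{H2}, we see that
$(\rho,\Phi(\rho))$ is the solution of \eqref{mem} with data $(\rho_0,r)$.

We first show that $r=0$. Since $\int\rho_t=\int\rho_0<\rho_c$, there is
$\beta>0$ with $\int(\vp_c-\vp_t)\ge\beta$ for a.e.\ $t$. So
$\int v_t\ge\beta t$. On the other hand $\Delta v_t\ge-\rho_c$ gives
$\|\nabla v_t\|^2\le\rho_c\vp_ct$. By Poincar\'e's inequality,
$|\{v_t=0\}|\le C/t$.

Thus for a.e.\ $\xi$ the Lipschitz function $t\mapsto v_t(\xi)$, which starts
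from $0$, eventually becomes positive. For each rational $s>0$, the times at
which $v_t(\xi)<s$ and $\vp_t(\xi)<\vp_c$ then form a set of positive measure.
At a.e.\ such time $\rho_t(\xi)=R(\vp_t(\xi))$, so \eqref{sol} and
\eqref{graph} give $r_s\rho_0\le\rho_t-R(\vp_t)=0$ at $\xi$. Hence
$r_s\rho_0=0$ for every $s$.

Now write
$$\eta_0^N=K(s-\psi^N_{s,K})+\Delta_N\psi^N_{s,K}+c^N_{s,K}.$$
Given $\eps>0$, choose $s$ with $2sM<\eps^2$, and then $K$ with
$\int r_{s,K}\,d\rho_0<\eps$. The first term is bounded in $L^\infty$, hence
relatively compact in $\cB$. The second has $H^{-1}$ norm at most $\eps$, by
\eqref{cor} and Remark \ref{RB} a). The third has $L^1$ norm at most $\eps$ for
large $N$. So the subsequence is relatively compact in $\cB$, and it converges
there to $\rho_0$. Since every subsequence contains one with a retention
function, the whole sequence converges.
\end{proof}

\end{document}
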